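# The reliability function of a discrete memoryless channel need not be convex or continuous

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer two basic questions about the channel reliability function E(R) in the negative. It need not be convex, even when all transition probabilities are positive. In fact, after rescaling the axes, it can approximate any continuous nonincreasing nonnegative function on a compact interval of positive rates. It also need not be continuous: we give an explicit channel for which E jumps between two finite positive values at a rate strictly between the zero-error capacity and the capacity.

## 1. Introduction

Logarithms are to base 2. For a discrete memoryless channel, let $P_e(M,n)$ be the least average error probability of a code with $M$ messages and length $n$. Put

$$E_n(R)=-\frac1n\log P_e(\lceil 2^{nR}\rceil,n),\qquad E(R)=\limsup_{n\to\infty}E_n(R).$$

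Let $C_0$ be the zero-error capacity and $C$ the capacity. On $(C_0,C)$, the function $E$ is finite, positive and nonincreasing. **Must it be convex there? Must it at least be continuous?**

### Best previous results

* The random-coding and sphere-packing bounds agree above the critical rate [1,2]. Hence $E$ is convex and continuous in that range.
* The straight-line theorem of Shannon, Gallager and Berlekamp [2], from 1967, gives the convexity inequality for chords whose right endpoint is at or above the critical rate. It leaves open the chords lying below that rate.
* Gallager's expurgated lower bound [1] and its multiletter limit are convex. The conjecture in [2] that this limit is tight at low rates would therefore have given convexity there. Katsman, Tsfasman and Vlăduţ [3] disproved that conjecture, and Dalai and Polyanskiy [4,5] gave elementary counterexamples. These results place $E$ above one particular convex curve, and do not decide convexity or continuity.
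* Work of Litsyn, Barg–McGregor and Burnashev sharpened the low-rate bounds for particular channels (see, for example, [6]). It does not decide the general questions.

To my knowledge both questions have remained open, and the only known discontinuity at a positive rate is the drop from $+\infty$ at $C_0$. This account of the literature is from memory. The proofs below use only textbook facts.

### New results

**Theorem 1 (every monotone shape occurs).** Let $0<\alpha<1$ and $\varepsilon>0$, and let $f:[\alpha,1]\to[0,\infty)$ be continuous and nonincreasing. There are $T,L>0$ and a channel with all transition probabilities positive and capacity greater than $T$ such that

$$\left|\frac{E_n(rT)}{L}-f(r)\right|\le\varepsilon\qquad\text{for all }r\in[\alpha,1]\text{ and all }n\ge1.$$

The same bound therefore holds for $E$. It holds throughout a nonempty open set of channels on the same alphabets.

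For example, take $\alpha=1/2$ and $\varepsilon<1/4$, with $f=1$ on $[1/2,1-\varepsilon]$ and $f(1)=0$. At rate $(1-\varepsilon)T$, the chord of $E$ between $T/2$ and $T$ has height at most $3\varepsilon L$, whereas $E\ge(1-\varepsilon)L$.

So **$E$ is not convex**, and it can exceed every convex lower bound by an arbitrarily large factor. In particular, no formula $E(R)=\sup_\rho[F_W(\rho)-\rho R]$ holds for all channels $W$, however $F_W$ is defined.

**Theorem 2 (an interior jump).** For every $L\ge10^8$ there is an explicit channel with $C_0\le168$ and $C\ge1007$ such that

$$\frac{L}{20000}-1008\le E(R)\le L+3024\qquad(168<R\le189),$$

$$0<E(R)\le3024\qquad(189<R<C).$$

In particular, **$E$ is discontinuous at $189\in(C_0,C)$**.

**Corollary 3.** There are a channel and a rate $R\in(C_0,C)$ for which $E_n(R)$ does not converge.

Section 5 shows that a jump is possible only when $C_0>0$.

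### The idea and its sources

Dalai and Polyanskiy [4] describe the pentagon channel by an additive distance that can be infinite. Their codes combine an outer Hamming-space code with Shannon's zero-error code $\{(u,2u)\}\subset\mathbb Z_5^2$, so that potentially harmful differences acquire infinite distance. Their converse multiplies Lovász's zero-error certificate by a second function. We use both halves of this method.

Shannon's code works because one symbol is tested against two sets, $\{0,\pm1\}$ and $\{0,\pm2\}$, that meet only at zero. We place such tests at *different positions of the block*, joined by a sparse graph. This prevents a difference of codewords from behaving in one way on part of the block and in another way on the rest. Such mixing is what makes random-coding bounds convex. We then match these codes with product certificates over *different fields at different rates*.

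The other borrowed ingredients are:

* the bounds of Lovász [7] and Haemers [8], and the gap between them for binary forms (compare Peeters [9]);
* the use of several primes, from Frankl–Wilson [10] and Alon [11];
* copying symbols along an expander, from Alon, Bruck, Naor, Naor and Roth [12];
* Gallager's sparse parity checks [13].

## 2. Two tools

### 2.1 From costs to channels

Let $X$ be a finite abelian group and put $N=\log|X|\ge1$. A *cost* is a function $w:X\to[0,\infty]$ with $w(0)=0$ and $w(-z)=w(z)$. Extend it additively to $X^n$. Define

$$\Delta_n(R)=\frac1n\max_{x^1,\dots,x^M\in X^n}\ \min_{a\ne b}w(x^a-x^b),\qquad M=\lceil2^{nR}\rceil.$$

Define a channel $W_w$ whose inputs are the elements of $X$ and whose outputs are the subsets of $X$ of size one or two. On input $x$, it outputs $\{x,x'\}$ with probability $2^{-w(x-x')}/|X|$ for each $x'\ne x$. With the remaining probability it outputs $\{x\}$.

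The output leaves at most two candidates for the input, so

$$N-1\le C(W_w)\le N.\tag{1}$$

**Lemma 4.** For the channel $W_w$, all $n\ge1$ and all $0<R\le N$,

$$\Delta_n(R)-N\le E_n(R)\le\Delta_n(R)+3N.$$

If $w$ is finite everywhere, the same holds for every channel in a neighbourhood of $W_w$.

*Proof.* For a channel $W$ put

$$\mu(x,x')=\sum_y\min\{W(y|x),W(y|x')\},\qquad B(x,x')=\sum_y\sqrt{W(y|x)W(y|x')}.$$

Both equal 1 when $x=x'$. For $W_w$ and $x\ne x'$, both equal $2^{-w(x-x')-N}$. Hence

$$\mu(x,x')\ge2^{-w(x-x')-N-1},\qquad B(x,x')\le2^{-w(x-x')}.\tag{2}$$

If $w$ is finite, these inequalities are strict for $x\ne x'$, so (2) persists in a neighbourhood of $W_w$. We use only (2) and $2\le M\le2^{nN}$.

Take a code attaining $\Delta_n(R)$. By the union–Bhattacharyya bound, maximum-likelihood decoding errs on message $a$ with probability at most

$$\sum_{b\ne a}\prod_iB(x_i^a,x_i^b)\le M2^{-n\Delta_n(R)}.$$

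This gives the lower bound on $E_n$.

Conversely, every code has messages $a\ne b$ with $w(x^a-x^b)\le n\Delta_n(R)$. For any decoder, their two error probabilities sum to at least

$$\sum_{\mathbf y}\min\{W^n(\mathbf y|x^a),W^n(\mathbf y|x^b)\}\ge\prod_i\mu(x_i^a,x_i^b)\ge2^{-n(\Delta_n(R)+N+1)}.$$

Dividing by $M$ gives $E_n(R)\le\Delta_n(R)+2N+1\le\Delta_n(R)+3N$. ∎

This proof bounds the maximal error from above and the average error from below. Theorems 1 and 2 and Corollary 3 therefore hold for either error criterion.

### 2.2 Product certificates

Let $0\in P=-P\subseteq X$. We use two kinds of certificate for $P$. Each is a function $g$ on $X$ that vanishes outside $P$.

* A *Fourier certificate* is real-valued, with $\hat g\ge0$ and $\hat g(0)>0$. Here $\hat g(\chi)=\sum_xg(x)\overline{\chi(x)}$, and $0$ denotes the trivial character. Its *value* is $|X|g(0)/\hat g(0)$.
* A *rank certificate* takes values in a field and has $g(0)\ne0$. Its *value* is the rank of the matrix $(g(x-x'))_{x,x'\in X}$.

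Certificates of the same kind, and over the same field, multiply: $g\otimes g'$ certifies $P\times P'$, and its value is the product of the two values. For either kind, the indicator of $0$ certifies $\{0\}$ with value $|X|$, and the constant 1 certifies $X$ with value 1.

**Lemma 5 (Lovász; Haemers).** If $P$ has a certificate of value $K$, then every list of more than $K^n$ words in $X^n$ has two entries whose difference lies in $P^n$.

*Proof.* Suppose $x^1,\dots,x^M$ has no such pair, and put $G=g^{\otimes n}$. The matrix $(G(x^a-x^b))_{a,b}$ is $g(0)^n$ times the identity.

In the rank case, it is a submatrix of a Kronecker power of rank $K^n$, so $M\le K^n$.

In the Fourier case, summing its entries gives

$$Mg(0)^n=|X|^{-n}\sum_\chi\hat G(\chi)\Big|\sum_a\chi(x^a)\Big|^2\ge|X|^{-n}\hat g(0)^nM^2.$$

Again $M\le K^n$. ∎

## 3. Proof of Theorem 1

By rescaling, assume $0\le f\le1$ and $\varepsilon<1$. Extend $f$ continuously to $\mathbb R$, constant on each side of $[\alpha,1]$. Put $\eta=\varepsilon/3$. Choose an integer $s\ge1/\alpha$ such that

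$$|f(r)-f(r')|\le\eta\quad\text{whenever }|r-r'|\le2/s.$$

Set

$$k=s+2,\qquad f_j=f(j/s),\qquad\beta=\frac1{4k^2},\qquad d=\left\lceil\frac2{\beta\eta}\right\rceil.$$

### Step 1. A sparse copying pattern

For every $n$ there are maps $\pi_1,\dots,\pi_d:[n]\to[n]$ with the following property.

> **(D)** If $U\subseteq[n]$ and $|U|\ge\beta n$, then at least $(1-\eta)n$ positions $i$ have $\pi_h(i)\in U$ for some $h$.

To see this, choose all values $\pi_h(i)$ independently and uniformly. Fix sets $U,I$ with $|U|\ge\beta n$ and $|I|\ge\eta n$. The probability that every $\pi_h(I)$ misses $U$ is at most $(1-\beta)^{d\eta n}\le e^{-2n}$. There are at most $4^n$ pairs $(U,I)$, and $4^ne^{-2n}<1$.

### Step 2. Sets of small rank that meet only at zero

Choose $t\ge2$ so large that $(\sqrt t,2\sqrt t]$ contains $k$ distinct primes $p_0,\dots,p_{k-1}$, and so that $\rho=(t+1)^{2\sqrt t}$ satisfies

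$$\rho^{(d+1)k}<2^t.\tag{3}$$

This is possible by the prime number theorem and because $\log\rho=o(t)$.

Let $A=\mathbb F_2^t$, write $|v|$ for Hamming weight, and put

$$S_j=\{v\in A:\ p_j\text{ divides }|v|\}.$$

Since $p_ip_j>t$,

$$S_i\cap S_j=\{0\}\qquad(i\ne j).\tag{4}$$

Over $\mathbb F_{p_j}$, the indicator of $S_j$ is $g_j(v)=1-|v|^{p_j-1}$. For $u,v\in\{0,1\}^t$, the weight of their difference in $A$ is $\sum_i(u_i+v_i-2u_iv_i)$. So every column of the matrix $(g_j(u-v))$ is a polynomial in $u\in\{0,1\}^t$ of degree at most $2\sqrt t$. These polynomials are spanned by at most $\rho$ multilinear monomials. Thus $S_j$ has a rank certificate over $\mathbb F_{p_j}$ of value at most $\rho$.

### Step 3. The channel

Let $X=(A^k)^{d+1}$. A letter consists of $(d+1)k$ elements of $A$, which we call *registers*, and $N=(d+1)kt$. For $0\le j<k$ put

$$P_j=\{0\}^j\times S_j^{(d+1)k-j}.$$

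By (4), distinct sets $P_j$ meet only at zero. By (3), $P_j$ has a rank certificate over $\mathbb F_{p_j}$ of value at most

$$2^{jt}\rho^{(d+1)k}<2^{(j+1)t}.\tag{5}$$

Set $T=st$ and $L=3N/\eta$. Define

$$w(z)=\begin{cases}0&z=0,\\ Lf_j&z\in P_j\setminus\{0\},\\ 4kL&z\notin\bigcup_jP_j.\end{cases}$$

This cost is finite, and $C(W_w)\ge N-1>T$. Capacity is continuous in the channel. Hence there is a nonempty open set of strictly positive channels near $W_w$ that have capacity greater than $T$ and satisfy Lemma 4. Fix any one of them.

Fix $n$ and $r\in[\alpha,1]$. Put $R=rT$ and $\ell=\lfloor rs\rfloor$. Then $1\le\ell\le s$ and

$$\ell t\le R<(\ell+1)t.$$

### Step 4. The converse

By (5) and Lemma 5, any list of $\lceil2^{nR}\rceil$ words has two entries whose difference lies in $P_{\ell-1}^n$. Therefore

$$\Delta_n(R)\le Lf_{\ell-1}\le L(f(r)+\eta).\tag{6}$$

### Step 5. The code

Let $\Sigma=A^{\ell+2}\times\{0\}^{k-\ell-2}\subseteq A^k$. A Hamming ball of radius $n/(2k)$ in $\Sigma^n$ has size at most

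$$2^n|\Sigma|^{n/(2k)}\le2^{n(1+t/2)}\le2^{nt}.$$

Greedy selection therefore gives an outer code in $\Sigma^n$ with minimum Hamming distance greater than $n/(2k)$ and with at least $2^{(\ell+1)tn}\ge\lceil2^{nR}\rceil$ words.

Encode it by the injective linear map $\Psi:\Sigma^n\to X^n$ given by

$$\Psi(u)_i=(u_i,u_{\pi_1(i)},\dots,u_{\pi_d(i)}).$$

Let $u$ be the difference of two distinct outer codewords, and put $z=\Psi(u)$. We claim that

$$w(z)\ge(1-\eta)nLf_{\ell+1}.\tag{7}$$

Let $F$ be the set of positions $i$ with $z_i\notin\bigcup_jP_j$. If $|F|\ge n/(4k)$, then $w(z)\ge nL$ and (7) holds.

Otherwise, more than $n/(4k)$ positions $i\notin F$ have $u_i\ne0$. At each of them, $z_i\in P_j$ for some $j$. Necessarily $j\le\ell+1$, because one of the first $\ell+2$ registers of $z_i$ is nonzero. By pigeonhole, there is a single $j\le\ell+1$ for which

$$U=\{i:\ u_i\ne0,\ z_i\in P_j\}$$

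has size at least $n/(4k^2)=\beta n$.

For each $i\in U$, the symbol $u_i$ has a register in $S_j\setminus\{0\}$. By (D), at least $(1-\eta)n$ letters of $z$ contain a copy of such a register. Each of these letters is nonzero and, by (4), lies in no $P_{j'}$ with $j'\ne j$. Its cost is therefore $Lf_j$ or $4kL$. Both are at least $Lf_{\ell+1}$, which proves (7).

Since $f_{\ell+1}\le1$, it follows that

$$\Delta_n(R)\ge L(f_{\ell+1}-\eta)\ge L(f(r)-2\eta).\tag{8}$$

Lemma 4 gives $|E_n(R)-\Delta_n(R)|\le3N=\eta L$. Together with (6) and (8), this gives $|E_n(R)/L-f(r)|\le3\eta=\varepsilon$. ∎

## 4. An exact jump

Theorem 1 gives arbitrarily steep drops. A discontinuity requires more: the code must meet the converse with no loss of rate. We achieve this with a tight Fourier certificate. We also keep all outer words, and use their syndromes to select cosets of a zero-error code.

### 4.1 Sparse parity checks

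**Lemma 6.** For every $n$ there is a binary $n\times2n$ matrix $H$, with at most three ones in each column, such that every nonzero vector in its kernel has weight greater than $n/10^4$.

*Proof.* Choose the columns independently, each as the sum of three independent uniformly random unit vectors in $\mathbb F_2^n$.

If $h$ given columns sum to zero, their $3h$ unit vectors can be split into equal pairs. There are at most $(3h)^{3h/2}$ pairings, and each consists of equal pairs with probability $n^{-3h/2}$. So the probability of failure is at most

$$\sum_{1\le h\le n/10^4}\binom{2n}{h}\Big(\frac{3h}{n}\Big)^{3h/2}\le\sum_{1\le h\le n/10^4}\Big(2e\sqrt{27h/n}\Big)^h\le\sum_{h\ge1}0.3^h<1.\qquad∎$$

### 4.2 Proof of Theorem 2

**Two sets.** Let $m=63$, $A=\mathbb F_2^m$ and $V=A\times A$. Define $Q:V\to\mathbb F_2$ by $Q(a,b)=a\cdot b$, and put

$$S_0=\{v:Q(v)=0\},\qquad S_1=\{0\}\cup\{v:Q(v)=1\}.$$

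Then $S_0\cap S_1=\{0\}$ and $\{0\}\times A\subseteq S_0$.

The function $1+Q$ is a rank certificate for $S_0$ over $\mathbb F_2$. Its value is at most $2m+2=128$, because

$$1+Q(a+a',b+b')=(1+a\cdot b)+a'\cdot b'+a\cdot b'+b\cdot a'.$$

For $S_1$, take the real function

$$g=\mathbf 1_{\{0\}}+2^{-m}\big(1-(-1)^Q\big).$$

It vanishes outside $S_1$ and has $g(0)=1$. Summing first over $a$ shows that

$$\sum_{a,b}(-1)^{a\cdot b+a\cdot\xi+b\cdot\zeta}=2^m(-1)^{\xi\cdot\zeta}.$$

Hence

$$\hat g(\omega)=1-(-1)^{Q(\omega)}+2^m\mathbf 1_{\{\omega=0\}}\ge0,\qquad\hat g(0)=2^m.$$

So $S_1$ has a Fourier certificate of value $2^{2m}/2^m=2^{63}$.

**The channel.** Let $X=V^8$, so that $N=1008$. Put

$$P_0=V\times\{0\}\times S_0^6,\qquad P_1=\{0\}\times S_1\times V^6.$$

Let $w=0$ on $P_1$, $w=L$ on $P_0\setminus P_1$, and $w=\infty$ elsewhere. The channel is $W_w$. By (1), $1007\le C\le1008$.

**The converses.** Multiplying certificates shows that:

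* $P_0$ has a rank certificate of value at most $2^{126}\cdot128^6=2^{168}$;
* $P_1$ has a Fourier certificate of value $2^{126}\cdot2^{63}=2^{189}$.

By Lemma 5,

$$\Delta_n(R)\le L\quad(R>168),\qquad\Delta_n(R)=0\quad(R>189).\tag{9}$$

In particular, $C_0\le168$.

**A code of rate exactly 189.** Take $H$ from Lemma 6. Applying it to each of the $m$ bit positions gives a linear map

$$H:V^n=A^{2n}\to A^n.$$

The symbol $c_i\in V$ corresponds to columns $2i-1$ and $2i$. By Lemma 6, any nonzero $c\in V^n$ with $Hc=0$ has more than $n/20000$ nonzero symbols.

For each $i$, choose $\pi_1(i),\dots,\pi_6(i)\in[n]$ so as to include every row in which column $2i-1$ or column $2i$ has a one. Repetitions are allowed.

Encode a message $(c,b)\in V^n\times A^n$ as $x\in X^n$, where

$$y_j=\big((Hc)_j,b_j\big)\in V,\qquad x_i=\big(c_i,\ y_i,\ y_{\pi_1(i)},\dots,y_{\pi_6(i)}\big).$$

This map is linear and injective, so the code has exactly $2^{189n}$ words.

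**Claim.** Every nonzero codeword has cost greater than $Ln/20000$.

Let $x$ be a nonzero codeword of finite cost. Every letter lies in $P_0\cup P_1$, so $y_j\in S_1$ for all $j$.

Suppose $c_i\ne0$. Then $x_i\notin P_1$, so $x_i\in P_0$. Therefore

$$y_{\pi_h(i)}\in S_0\cap S_1=\{0\}\qquad(h=1,\dots,6).$$

Thus $(Hc)_j=0$ for every row $j$ that involves a nonzero symbol of $c$. The other entries of $Hc$ vanish trivially, so $Hc=0$.

It follows that $y_j=(0,b_j)\in S_0\cap S_1$ for every $j$, so $b=0$. Since $x\ne0$, we must have $c\ne0$. Hence more than $n/20000$ positions have $c_i\ne0$. Each of them costs $L$, which proves the claim.

**Conclusion.** By linearity, the claim gives

$$\Delta_n(R)\ge L/20000\qquad(0<R\le189).\tag{10}$$

Lemma 4 turns (9) and (10) into the stated bounds. Positivity of $E$ below capacity is the random-coding theorem. Finally, for $L\ge10^8$ we have $L/20000-1008\ge3992>3024$, so $E$ jumps at 189. ∎

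### 4.3 Proof of Corollary 3

We attach a pentagon to the preceding construction. Let $X'=X\times\mathbb Z_5$, so that $N'=\log|X'|<1011$. Take $L=10^8$. Put $w'(z,u)=w(z)$ for $u\in\{0,\pm1\}$, and $w'(z,u)=\infty$ otherwise. Consider $W_{w'}$ at the rate

$$R^*=189+\tfrac12\log5.$$

The set $P_0\times\{0\}$ has finite cost and a rank certificate of value at most $5\cdot2^{168}$. With (1), this gives $C_0<R^*<C$.

*Even $n$.* Take the product of the code above with $n/2$ copies of Shannon's code $\{(u,2u):u\in\mathbb Z_5\}$. Every nonzero word of Shannon's code has an entry $\pm2$. So the product has exactly $2^{nR^*}$ words and minimum cost at least $5000n$. By Lemma 4, $E_n(R^*)\ge3989$.

*Odd $n$.* Lovász's function $\mathbf 1_{\{0\}}+(2\cos(\pi/5))^{-1}\mathbf 1_{\{\pm1\}}$ has Fourier transform

$$1+\frac{\cos(2\pi\omega/5)}{\cos(\pi/5)}\ge0,$$

which equals $\sqrt5$ at $\omega=0$. It therefore certifies $\{0,\pm1\}$ with value $\sqrt5$. So the zero-cost set $P_1\times\{0,\pm1\}$ has a Fourier certificate of value $2^{R^*}$.

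For odd $n$, the number $2^{nR^*}$ is irrational, so $\lceil2^{nR^*}\rceil>2^{nR^*}$. Lemma 5 gives $\Delta_n(R^*)=0$, and Lemma 4 gives $E_n(R^*)\le3033$. ∎

This corollary uses the standard convention that the code rate is at least $R$. It concerns one exceptional rate, and I make no claim about convergence at typical rates.

## 5. Jumps require positive zero-error capacity

The following puncturing argument may be folklore. It shows that Theorem 2, unlike Theorem 1, has no analogue for strictly positive channels.

**Proposition 7.** Suppose $C_0=0$. Let $\tau$ be the smallest positive transition probability, and put $\lambda=\log(1/\tau)$. Then, for $0<R<R'$,

$$0\le E(R)-E(R')\le(R'/R-1)\lambda.$$

*Proof.* We first show that

$$P_e(M,n+1)\ge\tau P_e(M,n).\tag{11}$$

For a nonnegative vector $q$, put

$$\Phi(q)=\sum_aq_a-\max_aq_a=\min_b\sum_{a\ne b}q_a.$$

This function is homogeneous and nondecreasing in each coordinate. The optimal average error of a code is $1/M$ times the sum, over output words, of $\Phi$ applied to the vector of likelihoods.

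Take a code of length $n+1$ and fix the first $n$ outputs. Let $q$ be their likelihood vector, and let $a^*$ maximize $q_a$. Since $C_0=0$, any two inputs share a possible output. Assign to each $a\ne a^*$ a final output that is possible under both $a$ and $a^*$. Let $I_y$ be the set of messages assigned to $y$.

If $I_y$ is nonempty, keep only the coordinates in $I_y\cup\{a^*\}$ and lower their final transition probabilities to $\tau$. By monotonicity, the final output $y$ contributes at least $\tau\sum_{a\in I_y}q_a$. Summing over $y$ gives at least $\tau\Phi(q)$. Summing over the first $n$ outputs proves (11).

Since $P_e(M,0)\ge1/2$ for $M\ge2$, inequality (11) shows that $E\le\lambda<\infty$ at positive rates.

Now put $n'=\lfloor nR/R'\rfloor$. By (11) and the monotonicity of $P_e$ in $M$,

$$n'E_{n'}(R')\ge nE_n(R)-(n-n')\lambda.$$

Dividing by $n'$ and taking upper limits gives

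$$E(R')\ge(R'/R)E(R)-(R'/R-1)\lambda.$$

The result follows because $E$ is nonnegative and nonincreasing. ∎

## 6. Conclusion

The two questions have the following answers on $(C_0,C)$.

| Class of channels | Always convex? | Always continuous? |
|---|---|---|
| $C_0=0$ | No (Theorem 1) | Yes (Proposition 7) |
| $C_0>0$ | No (Theorem 2) | No (Theorem 2) |

The alphabets used here are large and have not been optimized. The results do not decide convexity for any particular small channel, such as the binary symmetric channel.

## References

1. R. G. Gallager, A simple derivation of the coding theorem and some applications, *IEEE Trans. Inf. Theory*, 1965.
2. C. E. Shannon, R. G. Gallager, E. R. Berlekamp, Lower bounds to error probability for coding on discrete memoryless channels, I and II, *Information and Control*, 1967.
3. G. L. Katsman, M. A. Tsfasman, S. G. Vlăduţ, Spectra of linear codes and error probability of decoding, in *Coding Theory and Algebraic Geometry*, 1992.
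4. M. Dalai, Y. Polyanskiy, Bounds on the reliability of a typewriter channel, arXiv:1607.05064, 2016.
5. M. Dalai, Y. Polyanskiy, Bounds on the reliability function of typewriter channels, *IEEE Trans. Inf. Theory*, 2018.
6. A. Barg, A. McGregor, Distance distribution of binary codes and the error probability of decoding, *IEEE Trans. Inf. Theory*, 2005.
7. L. Lovász, On the Shannon capacity of a graph, *IEEE Trans. Inf. Theory*, 1979.
8. W. Haemers, On some problems of Lovász concerning the Shannon capacity of a graph, *IEEE Trans. Inf. Theory*, 1979.
9. R. Peeters, Orthogonal representations over finite fields and the chromatic number of graphs, *Combinatorica*, 1996.
10. P. Frankl, R. M. Wilson, Intersection theorems with geometric consequences, *Combinatorica*, 1981.
11. N. Alon, The Shannon capacity of a union, *Combinatorica*, 1998.
12. N. Alon, J. Bruck, J. Naor, M. Naor, R. M. Roth, Construction of asymptotically good low-rate error-correcting codes through pseudo-random graphs, *IEEE Trans. Inf. Theory*, 1992.
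13. R. G. Gallager, Low-density parity-check codes, *IRE Trans. Inf. Theory*, 1962.
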